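\documentclass[11pt]{article}
\usepackage{a4wide,times,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{\noindent{\bf Proof} }{\hfill$\square$\medskip}

\newcommand\mi[1]{\operatorname{mi}({#1})}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\N{\mathbb{N}}

\begin{document}

\begin{center}
{\bf\Large Irreducible components, Betti numbers and decision trees}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A Boolean function that has a DNF with $r$ terms and a CNF with $s$ clauses has a decision tree with at most $\exp((1+\ln r)(1+\ln s))$ leaves. This removes the number of variables from the 1989 bound of Ehrenfeucht and Haussler and matches the lower bound of Jukna, Razborov, Savick\'y and Wegener. The same quantity bounds every multigraded Betti number of a monomial ideal with $r$ generators and $s$ irreducible components, and here too the exponent is optimal up to a constant factor.
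\end{abstract}

\section{Introduction}

We determine how complicated a set can be when the set and its complement both have short descriptions. Recall that the size of a decision tree is its number of leaves. Suppose a Boolean function of $n$ variables has a disjunctive and a conjunctive normal form (a DNF and a CNF), each of size at most $N$. Ehrenfeucht and Haussler proved that it has a decision tree of size $\exp(O(\log n\cdot\log^2N))$ (\cite{EH}). Jukna, Razborov, Savick\'y and Wegener found functions that need size $\exp(\Omega(\log^2N))$ (\cite{JRSW}; see also Chapter 14 of \cite{Jukna}). Since $n$ can be as large as $N$, the exponents differ by up to a factor $\log N$, and to our knowledge the gap has remained open. We close it by showing that the lower bound is the truth.

For monotone functions this is a question about monomial ideals. The terms of the DNF are the generators of a squarefree ideal, and the clauses of the CNF are its associated primes. Decision trees bound homology (\cite{KSS}, \cite{Forman}), so the same gap arises when one estimates the Betti numbers of a simplicial complex from its numbers of facets and minimal nonfaces.

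Our point of view resembles that of Phan's minimal monomial ideals (\cite{Phan}). He identifies a variable with the filter of those elements of the lcm-lattice that it divides. A set of variables then generates a prime containing the ideal exactly when its filters cover the atoms, and nested filters can be merged into a single variable. In this description the number of variables plays no role, and we keep it out of our argument as well. We work on a product of chains, and we measure a cut of a chain only by the proportions of generators and components that it separates off.

The closest earlier argument is the one in \cite{EH} and in the first dualization algorithm of Fredman and Khachiyan (\cite{FK}; see \cite{BEGKM} for products of chains). It uses the uniform measure to find a short term, and from it a variable that makes progress on one of its two branches. The other branch may make almost none, which causes the extra logarithm. (The faster second algorithm of \cite{FK} does not produce a decision tree.) Our new step is to choose the measure last: if no cut is good on both sides at once, the failures themselves define a product measure whose total mass is less than one. Reading branching ratios as probabilities is a familiar device in the analysis of backtracking (\cite{Kullmann}).

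In Section~\ref{dissection section} we prove the main estimate, Theorem~\ref{main theorem}.

In Section~\ref{ideal section} we deduce that the quotient by a monomial ideal has a short filtration by complete intersections, and we bound its Betti numbers. Phan's construction carries the bound over to the homology and the M\"obius function of finite atomic lattices.

In Section~\ref{boolean section} we treat arbitrary Boolean functions, and then arbitrary boxes with any number of colors. As a corollary, the bound $\exp(O(\log^3N))$ of Filmus, Hirsch, Riazanov, Smal and Vinyals for tree-like refutations of hitting formulas (\cite{FHRSV}) improves to $\exp(O(\log^2N))$.

Finally, in Section~\ref{sharp section} we show that the exponent has the right order, even for Euler characteristics and even when the two descriptions have very different lengths.

\section{Dissections of a Product of Chains}\label{dissection section}

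Let $X=X_1\times\cdots\times X_n$ be a product of finite nonempty chains. A {\em segment} of $X_i$ is a nonempty initial or final interval. A {\em box} is a product $C=C_1\times\cdots\times C_n$ of nonempty intervals $C_i\subseteq X_i$, called its {\em sides}. An {\em orthant} is a box whose sides are all segments. Families of boxes may have repeated members.

A {\em cut} of $X$ consists of an index $i$ and a partition of $X_i$ into an initial segment $D$ and a final segment $U$. For a segment $T$ of $X_i$, write $X(T)$ for the set of points of $X$ whose $i$th coordinate lies in $T$. A {\em dissection} of $X$ is either $\{X\}$ or, for some cut, the union of a dissection of $X(D)$ and a dissection of $X(U)$. Its members are called {\em cells}. Thus a dissection is the set of leaves of a decision tree in which each query compares one coordinate with a threshold. For $r,s\geq1$ put
$$\Phi(r,s):=\exp\big((1+\ln r)(1+\ln s)\big).$$

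\begin{theorem}\label{main theorem}
Let $\cA$ and $\cB$ be families of $r\geq1$ and $s\geq1$ orthants that together cover $X$. Assume $A\cap B=\emptyset$ for all $A\in\cA$ and $B\in\cB$. Then $X$ has a dissection into at most $\Phi(r,s)$ cells, each contained in $\bigcup\cA$ or in $\bigcup\cB$.
\end{theorem}

\begin{example}\rm\label{and example}
Let $X=\{0,1\}^n$. Let $\cA$ consist of the point $(1,\ldots,1)$, and let $\cB$ consist of the $n$ facets of the cube that miss it. A dissection must cut all $n$ coordinates to isolate this point, so it has at least $n+1$ cells. The theorem gives $\Phi(1,n)=en$.
\end{example}

The proof requires a way of finding a good cut.

\begin{definition}\rm
A {\em weight} $\rho$ assigns a number $\rho(T)\in(0,1]$ to each segment $T$ of each $X_i$, in such a way that $\rho(X_i)=1$ and $\rho(T)\leq\rho(T')$ whenever $T\subseteq T'$. For an interval $T=[p,q]$ of $X_i$, set $T^+=\{x:\,x\geq p\}$ and $T^-=\{x:\,x\leq q\}$, and define $\rho(T):=\min(\rho(T^+),\rho(T^-))$. On segments this agrees with the given value. For a box $C$, define $\rho(C):=\prod_i\rho(C_i)$.
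\end{definition}

\begin{lemma}\label{cut lemma}
Let $\rho$ be a weight and let $\cC$ be a family of boxes covering $X$. If $\sum_{C\in\cC}\rho(C)<1$, then some cut satisfies $\rho(D)+\rho(U)\leq1$.
\end{lemma}
\begin{proof}
Suppose $\rho(D)+\rho(U)>1$ for every cut. The final segments of $X_i$ are nested, $\rho$ is monotone on them, and $\rho(X_i)=1$. Hence there is a probability measure $\pi_i$ on $X_i$ with $\pi_i(U)=\rho(U)$ for every final segment $U$. If $D\neq X_i$ is an initial segment with complement $U$, then
$$\pi_i(D)=1-\rho(U)<\rho(D).$$
Therefore $\pi_i(T)\leq\min(\pi_i(T^+),\pi_i(T^-))\leq\rho(T)$ for every interval $T$. The product measure $\pi=\pi_1\times\cdots\times\pi_n$ then satisfies
$$1=\pi(X)\leq\sum_{C\in\cC}\pi(C)\leq\sum_{C\in\cC}\rho(C)<1,$$
a contradiction.
\end{proof}

\begin{proof}{\bf of Theorem~\ref{main theorem}}
We use induction on $\#X$. The hypotheses cannot hold when $\#X=1$. Put $u=1+\ln r$ and $v=1+\ln s$. For a segment $T$ of $X_i$, let $a(T)$ be the proportion of members of $\cA$ whose $i$th side misses $T$, and let $b(T)$ be the corresponding proportion for $\cB$. Define
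\begin{equation}\label{weight equation}
\rho(T):=\exp\big(-\max(a(T)\,v,\ b(T)\,u)\big).
\end{equation}
Both $a$ and $b$ vanish on $X_i$ and do not increase as $T$ grows, so $\rho$ is a weight.

Let $A\in\cA$. Every $B\in\cB$ is disjoint from $A$, so $A_i\cap B_i=\emptyset$ for some $i$. Hence $\sum_ib(A_i)\geq1$, and
$$\rho(A)\leq\exp\Big(-u\sum_ib(A_i)\Big)\leq e^{-u}=\frac1{er}.$$
In the same way $\rho(B)\leq1/(es)$ for all $B\in\cB$. The total weight of the cover is at most $2/e<1$, so Lemma~\ref{cut lemma} provides a cut with $\rho(D)+\rho(U)\leq1$.

It now suffices to show, for $T=D$ and for $T=U$, that $X(T)$ has a dissection of the required kind with at most $\rho(T)e^{uv}$ cells. Exactly $r'=(1-a(T))r$ members of $\cA$ and $s'=(1-b(T))s$ members of $\cB$ meet $X(T)$. Their intersections with $X(T)$ are orthants of $X(T)$, and they cover it.

If $r'=0$ or $s'=0$, the single cell $X(T)$ will do. Indeed $\rho(T)e^{uv}\geq1$, because $a(T)\leq1\leq u$ and $b(T)\leq1\leq v$.

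Otherwise the induction hypothesis gives a dissection with at most $e^{u'v'}$ cells, where $u'=1+\ln r'$ and $v'=1+\ln s'$. Since $\ln(1-t)\leq-t$, we have $1\leq u'\leq u-a(T)$ and $1\leq v'\leq v-b(T)$. It follows that $u'v'\leq uv-a(T)v$ and $u'v'\leq uv-b(T)u$. By Equation~\ref{weight equation}, this says $e^{u'v'}\leq\rho(T)e^{uv}$.
\end{proof}

\begin{example}\rm
In Example~\ref{and example} every cut has $\rho(U)=e^{-1/n}$ and $\rho(D)=1/(en)$, and the sum is at most $1$. The branch $U$ removes only one orthant. This small gain is enough, because the branch $D$ is very cheap.
\end{example}

\section{Monomial Ideals and Atomic Lattices}\label{ideal section}

Fix a field $k$ and let $S=k[y_1,\ldots,y_n]$. Recall that a monomial ideal is irreducible if it is generated by powers of variables, and that every monomial ideal is an intersection of irreducible ones. We write $\beta_{i,b}(S/I)$ for the $i$th Betti number in multidegree $b\in\N^n$.

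\begin{theorem}\label{filtration theorem}
Let $I\subset S$ be a nonzero proper monomial ideal that is generated by $r$ monomials and is an intersection of $s$ irreducible monomial ideals.
\begin{itemize}
\item[(i)] $S/I$ has a multigraded filtration with at most $\Phi(r,s)$ factors, each of which is a shift of $S/J$ for an ideal $J$ generated by powers of variables. If $I$ is squarefree, then each $J$ can be taken to be prime.
\item[(ii)] $\sum_i\beta_{i,b}(S/I)\leq\Phi(r,s)$ for every $b\in\N^n$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $K$ be the largest exponent occurring in the generators of $I$ or of the $s$ components. In the squarefree case we take the components to be primes, so that $K=1$. Put $X=\{0,\ldots,K\}^n$. Whether $y^c$ lies in $I$ depends only on the point of $X$ obtained by truncating each $c_i$ at $K$.

The points of $X$ divisible by a given generator form an orthant. So do the points outside a given component. These two families cover $X$, and each member of the first is disjoint from each member of the second. Apply Theorem~\ref{main theorem} and pull the dissection back to $\N^n$. This divides $\N^n$, by successive cuts, into at most $\Phi(r,s)$ boxes. The monomials of each box lie either all inside $I$ or all outside $I$.

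For a box $C=\prod_i[p_i,q_i)$ with $q_i\in\N\cup\{\infty\}$, set
$$M_C:=y^pS\,\big/\,\big(y^pS\cap(I+(y_i^{q_i}:\,q_i<\infty))\big).$$
The monomials of $C$ outside $I$ form a basis of $M_C$, and $M_{\N^n}=S/I$. A cut of $C$ gives an exact sequence
$$0\to M_{C(U)}\to M_C\to M_{C(D)}\to0.$$
Hence $S/I$ has a filtration whose factors are the modules $M_C$ for the cells $C$. If $C$ lies inside $I$, then $M_C=0$. Otherwise $M_C$ is the shift by $p$ of $S/(y_i^{q_i-p_i}:\,q_i<\infty)$. When $K=1$, every finite side is $[0,1)$, so this ideal is prime. This proves $(i)$.

Each nonzero factor is resolved by a Koszul complex whose basis elements have pairwise distinct multidegrees. It therefore has total Betti number at most $1$ in degree $b$. Betti numbers are subadditive in short exact sequences, and $(ii)$ follows.
\end{proof}

One cannot sum $(ii)$ over all $b$: the ideal $(y_1,\ldots,y_n)$ has $r=n$ and $s=1$, while its total Betti number is $2^n$.

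\begin{corollary}\label{complex corollary}
Let $\Delta$ be a simplicial complex with $r\geq1$ minimal nonfaces and $s\geq1$ facets. Then $\sum_i\dim_k\tilde H_i(\Delta;k)\leq\Phi(r,s)$. In particular $|\tilde\chi(\Delta)|\leq\Phi(r,s)$.
\end{corollary}
\begin{proof}
The Stanley--Reisner ideal of $\Delta$ has $r$ generators and is an intersection of $s$ primes. By Hochster's formula, the sum is its total Betti number in degree $(1,\ldots,1)$.
\end{proof}

We now turn to lattices. Let $\hat L$ be a finite atomic lattice with $r\geq2$ atoms, and let $\mi L$ be the set of its meet-irreducible elements other than $\hat0$ and $\hat1$. Partition $\mi L$ into chains $\gamma_1,\ldots,\gamma_n$, and put $X_i=\gamma_i\cup\{\hat1\}$. Let $s_\gamma$ be the number of maximal elements, in the product order, of
$$\{(l_1,\ldots,l_n)\in X_1\times\cdots\times X_n:\ l_1\wedge\cdots\wedge l_n=\hat0\}.$$
When all the chains are singletons, $s_\gamma$ counts the minimal subsets of $\mi L$ with meet $\hat0$. These are the associated primes of Phan's minimal ideal $M(L)$ (\cite{Phan}, Proposition 3.3).

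We will use Theorem 2.1 of Gasharov, Peeva and Welker (\cite{GPW}). It states that if $y^b\neq1$ belongs to the lcm-lattice of $I$ and $i\geq1$, then $\beta_{i,b}(S/I)$ is the dimension of $\tilde H_{i-2}$ of the open interval $(1,y^b)$ in that lattice.

\begin{theorem}\label{lattice theorem}
For every $z\in\hat L-\{\hat0\}$ we have
$$|\mu(\hat0,z)|\leq\sum_i\dim_k\tilde H_i\big((\hat0,z);k\big)\leq\Phi(r,s_\gamma).$$
\end{theorem}
\begin{proof}
We use the depolarized minimal ideal of \cite{Phan}, Proposition 4.1. Write $X_i=\{l_{i,0}<\cdots<l_{i,n_i}=\hat1\}$, and let $c_i(z)$ be the least $j$ with $z\leq l_{i,j}$. Then $c(\hat0)=0$, and $c(z\vee z')$ is the coordinatewise maximum of $c(z)$ and $c(z')$. Every element is the meet of the members of $\mi L$ above it, so $z=\bigwedge_il_{i,c_i(z)}$ and $c$ is injective. Hence $z\mapsto y^{c(z)}$ identifies $\hat L$ with the lcm-lattice of
$$\overline M:=\big(y^{c(a)}:\ a\text{ an atom of }\hat L\big).$$

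A monomial $y^j$ lies in $\overline M$ if and only if some atom lies below every $l_{i,\min(j_i,n_i)}$, that is, if and only if the meet of these elements is not $\hat0$. It follows that $\overline M$ is the intersection of the $s_\gamma$ irreducible ideals
$$\big(y_i^{j_i+1}:\ j_i<n_i\big),$$
where $(l_{1,j_1},\ldots,l_{n,j_n})$ runs over the maximal tuples with meet $\hat0$. The second inequality now follows from Theorem~\ref{filtration theorem} and the formula of \cite{GPW}. The first holds because $\mu(\hat0,z)$ is the reduced Euler characteristic of $(\hat0,z)$.
\end{proof}

Since Betti numbers depend only on the lcm-lattice, the number $s$ in Theorem~\ref{filtration theorem} $(ii)$ can always be replaced by $s_\gamma$, computed in the lcm-lattice of $I$. This can be much smaller.

\begin{example}\rm
The ideal $(y_1y_2,\ y_3y_4,\ \ldots,\ y_{2r-1}y_{2r})$ has $2^r$ associated primes. Its lcm-lattice is Boolean, and $s_\gamma=1$.
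\end{example}

\begin{example}\rm
Let $\hat L$ be the lattice of intervals of $\{0,\ldots,d\}$, including the empty one. Its meet-irreducible elements are the proper initial and final segments. Taking all chains to be singletons gives $s_\gamma=\binom{d+1}2$. Taking the two obvious chains gives $\overline M=(y_1,y_2)^d$ and $s_\gamma=d$.
\end{example}

\section{Boolean Functions and Colored Boxes}\label{boolean section}

Theorem~\ref{main theorem} allows orthants that point in different directions, so it is not restricted to monotone functions.

\begin{theorem}\label{boolean theorem}
Let $f:\{0,1\}^n\to\{0,1\}$ be nonconstant. If $f$ has a DNF with $r$ terms and a CNF with $s$ clauses, then $f$ has a decision tree of size at most $\Phi(r,s)$.
\end{theorem}
\begin{proof}
Discard contradictory terms and tautological clauses. The orthants of $X=\{0,1\}^n$ are its subcubes, and a cut is a query of one variable. Let $\cA$ consist of the subcubes on which the terms are true, and let $\cB$ consist of the subcubes on which the clauses are false. Then $\bigcup\cA=f^{-1}(1)$ and $\bigcup\cB=f^{-1}(0)$, so Theorem~\ref{main theorem} applies.
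\end{proof}

At the cost of a constant factor in the exponent, we can allow arbitrary boxes and any number of colors.

\begin{theorem}\label{color theorem}
Let a product of finite chains $X$ be covered by $N$ colored boxes, and assume that boxes of different colors are disjoint. Then $X$ has a dissection into at most $\exp(4(1+\ln N)^2)$ cells, each contained in the union of the boxes of one color.
\end{theorem}
\begin{proof}
Fix a largest color class. Call its boxes {\em major} and the remaining $s$ boxes {\em minor}. If $s=0$, one cell suffices. For $s\geq1$ put $u=1+\ln N$ and $v=1+\ln s\leq u$. We prove the bound $e^{4uv}$ by induction on $\#X$.

For an interval $T$ of $X_i$, let $a(T)$ be the proportion of all boxes whose $i$th side misses $T$, and let $b(T)$ be the corresponding proportion of minor boxes. On segments define the weight
$$\rho(T):=\exp\big(-4\max(a(T)\,v,\ b(T)\,u)\big).$$
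An interval that misses $T$ lies entirely below or entirely above $T$, so it misses $T^+$ or $T^-$. Hence $\max(a(T^+),a(T^-))\geq a(T)/2$, and likewise for $b$. For every interval $T$ we obtain
$$\rho(T)\leq\exp\big(-2\max(a(T)\,v,\ b(T)\,u)\big).$$

A major box $C$ is disjoint from all minor boxes, so $\sum_ib(C_i)\geq1$ and $\rho(C)\leq e^{-2u}$. The color class of a minor box $C$ has at most $N/2$ members, so $\sum_ia(C_i)\geq1/2$ and $\rho(C)\leq e^{-v}$. The total weight is at most $Ne^{-2u}+se^{-v}\leq e^{-2}+e^{-1}<1$. By Lemma~\ref{cut lemma}, some cut has $\rho(D)+\rho(U)\leq1$.

Let $T$ be $D$ or $U$. Then $N'=(1-a(T))N$ boxes meet $X(T)$. The number $s'$ of them that lie outside a largest color class of the restricted family is at most $(1-b(T))s$. If $s'=0$, use one cell, and note that $1\leq\rho(T)e^{4uv}$. Otherwise, exactly as in the proof of Theorem~\ref{main theorem},
$$(1+\ln N')(1+\ln s')\leq uv-\max(a(T)\,v,\ b(T)\,u),$$
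and induction gives at most $\rho(T)e^{4uv}$ cells. Adding the bounds for $D$ and $U$ completes the proof.
\end{proof}

Giving every box its own color, we see that any partition of a box into $N$ boxes is refined by a dissection with $\exp(O(\log^2N))$ cells, whatever the dimension.

A CNF is a {\em hitting formula} if any two of its clauses contain a pair of opposite literals. Filmus, Hirsch, Riazanov, Smal and Vinyals proved that unsatisfiable hitting formulas with $N$ clauses have tree-like resolution refutations of size $\exp(O(\log^3N))$, and that polynomial size is not always possible (\cite{FHRSV}).

\begin{corollary}
An unsatisfiable hitting formula with $N$ clauses has a tree-like resolution refutation with at most $\exp(4(1+\ln N)^2)$ leaves.
\end{corollary}
\begin{proof}
The subcubes on which the clauses are false partition $\{0,1\}^n$. Theorem~\ref{color theorem} gives a decision tree of the stated size in which every leaf falsifies a clause. By the standard correspondence, such a tree yields a tree-like resolution refutation with no more leaves.
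\end{proof}

\section{Sharpness}\label{sharp section}

The lower bound of \cite{JRSW} shows that Theorem~\ref{boolean theorem} has the right exponent when $r=s$. We close by showing that the homological bounds are sharp as well. The ideals are built from the same ingredients as the functions of \cite{JRSW}, namely majority gates and alternating binary formulas.

For a nonzero proper squarefree ideal $I\subset S$, let $r(I)$ be the number of minimal generators and $s(I)$ the number of associated primes. Let $\tau(I)$ be the total Betti number of $S/I$ in degree $(1,\ldots,1)$. Say $I$ is {\em concentrated} if only one homological degree contributes to $\tau(I)$. In that case $\tau(I)$ is the absolute value of the reduced Euler characteristic of the Stanley--Reisner complex.

\begin{lemma}\label{product lemma}
Let $I\subset S$ and $J\subset S'$ be nonzero proper squarefree ideals in disjoint sets of variables. In $S\otimes_kS'$ we have
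\begin{itemize}
\item[(i)] $r(I+J)=r(I)+r(J)$ and $s(I+J)=s(I)s(J)$,
\item[(ii)] $r(IJ)=r(I)r(J)$ and $s(IJ)=s(I)+s(J)$,
\item[(iii)] $\tau(I+J)=\tau(IJ)=\tau(I)\tau(J)$.
\end{itemize}
If $I$ and $J$ are concentrated, then so are $I+J$ and $IJ$.
\end{lemma}
\begin{proof}
The associated primes of $I+J$ are the sums of a prime of $I$ and a prime of $J$. Those of $IJ=I\cap J$ are the primes of $I$ together with the primes of $J$. The counts of generators are immediate. The quotient by $I+J$ is $S/I\otimes_kS'/J$, and $IJ\cong I\otimes_kJ$. In both cases the minimal resolution is the tensor product of the minimal resolutions of the factors, which gives the remaining assertions.
\end{proof}

\begin{theorem}\label{sharp theorem}
Suppose $144\leq r\leq s\leq2^{\sqrt r}$, or the same with $r$ and $s$ exchanged. Then there is a concentrated squarefree ideal $I$ with $r(I)\leq r$, $s(I)\leq s$ and
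$$\tau(I)\geq\exp\Big(\frac{\ln r\,\ln s}{72}\Big).$$
\end{theorem}
\begin{proof}
Let $I_0=(y_1y_2,\,y_1y_3,\,y_2y_3)$. Its Stanley--Reisner complex consists of three points, so $I_0$ is concentrated, $r(I_0)=s(I_0)=3$ and $\tau(I_0)=2$. Define $I_{h+1}=J_1J_2+J_3J_4$, where $J_1,\ldots,J_4$ are copies of $I_h$ in disjoint variables. By Lemma~\ref{product lemma},
$$r(I_{h+1})=2r(I_h)^2,\qquad s(I_{h+1})=4s(I_h)^2,\qquad\tau(I_{h+1})=\tau(I_h)^4.$$
Therefore $2r(I_h)=6^{2^h}$, $4s(I_h)=12^{2^h}$ and $\tau(I_h)=2^{4^h}$.

Assume $r\leq s$. Choose the largest $h$ for which $\lambda:=2^h\ln12$ is at most $\frac12\ln r$. It exists because $r\geq144$, and it satisfies $\lambda>\frac14\ln r$. Put $t=\lfloor(\ln s)/\lambda\rfloor$. Then $t\geq(\ln s)/(2\lambda)$ and $t\leq\ln s\leq\sqrt r$.

Let $I$ be the sum of $t$ copies of $I_h$ in disjoint variables. Then $r(I)\leq te^\lambda\leq r$ and $s(I)\leq e^{t\lambda}\leq s$, while
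$$\ln\tau(I)=\frac{t\lambda^2\ln2}{(\ln12)^2}\geq\frac{\ln2}{8(\ln12)^2}\,\ln r\,\ln s\geq\frac{\ln r\,\ln s}{72}.$$
If $s\leq r$, exchange the roles of $r$ and $s$ and use the product of $t$ copies.
\end{proof}

By the proof of Theorem~\ref{filtration theorem}, every decision tree for membership in a squarefree ideal $I$ has at least $\tau(I)$ leaves. Combining the upper and lower bounds gives the following.

\begin{corollary}
For $r$ and $s$ as in Theorem~\ref{sharp theorem}, each of the following maxima is $\exp(\Theta(\log r\log s))$:
\begin{itemize}
\item[(i)] the least size of a decision tree, over Boolean functions that have a DNF with at most $r$ terms and a CNF with at most $s$ clauses;
\item[(ii)] a multigraded Betti number, over monomial ideals with at most $r$ generators and at most $s$ irreducible components;
\item[(iii)] the absolute value of the reduced Euler characteristic, over simplicial complexes with at most $r$ minimal nonfaces and at most $s$ facets.
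\end{itemize}
\end{corollary}

We have not determined the best constant in the exponent.

\end{document}
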